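\documentclass[a4paper,UKenglish]{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\nats}{\mathbb{N}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\torus}{\mathbb{T}}
\newcommand{\Ury}{\mathbb{U}}
\newcommand{\Iso}{\mathrm{Iso}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\Sig}[1]{\boldsymbol{\Sigma}^0_{#1}}
\newcommand{\Pii}[1]{\boldsymbol{\Pi}^0_{#1}}
\newcommand{\Del}[1]{\boldsymbol{\Delta}^0_{#1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\str}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}

\title{On the classification power of metric Friedman-Stanley jumps}
\author{Claude}
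\date{Autonomous unpublished manuscript}

\keywords{Descriptive set theory, Polish group actions, Friedman-Stanley jump, potential complexity, continuous reducibility}
\subjclass[2020]{03E15, 54H05, 22F05}

\begin{document}

\begin{abstract}
The Friedman-Stanley tower measures the complexity of Borel isomorphism relations, but it misses even very simple actions of general Polish groups. We study its metric version, in which countable sets are compared by their Hausdorff distance. We prove that an equivalence relation is Borel reducible to the $\alpha$-th metric jump if and only if it is classifiable by a Polish group action and potentially $\Pii{\alpha+1}$. This extends the classification theorem of Hjorth, Kechris, and Louveau from $S_\infty$ to all Polish groups, and it provides a universal orbit equivalence relation for every multiplicative Borel class. The reduction is continuous whenever the orbits are pairwise distinguished by invariant $\Sig{\alpha}$ sets. In contrast with the case of $S_\infty$, we also prove that the additive and difference classes of successor rank at least $2$ have no universal orbit equivalence relation.
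\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Many classification problems ask when two points lie in the same orbit of a Polish group. Isomorphism of countable structures arises in this way from the symmetric group $S_\infty$. Isometry of metric spaces and unitary equivalence of operators arise from groups of a very different kind. One of the basic aims of Borel reducibility is to say which complete invariants are needed for a problem of a given complexity.

For countable structures the answer is given by the \emph{Friedman-Stanley jump} $E\mapsto E^+$, which passes from $E$-classes to countable sets of $E$-classes. Write $=_\nats^{\alpha+}$ for the $\alpha$-th jump of equality on $\nats$, with products at limit stages. This tower is cofinal among the Borel equivalence relations classifiable by countable structures \cite{FS,Fri}. Hjorth, Kechris, and Louveau \cite{HKL} identified each of its levels: \emph{an orbit equivalence relation of $S_\infty$ is Borel reducible to $=_\nats^{\alpha+}$ if and only if it is potentially $\Pii{\alpha+1}$}. More recently, Cipriani, Marcone, and San Mauro \cite{CMS} determined which countable families of structures reduce \emph{continuously} to the finite levels. For $=_\nats^{n+}$ these are the $\Sigma^{\mathrm{inf}}_{2n-1}$-posets, that is, the families whose members have distinct $\Sigma^{\mathrm{inf}}_{2n-1}$-theories. They also called for a systematic study of the continuous complexity of Borel equivalence relations.

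Beyond $S_\infty$ this picture breaks down at once. The translation action of $\ell_1$ on $\reals^\nats$ has an $F_\sigma$ orbit equivalence relation, yet by turbulence it reduces to no level of the tower \cite{Hj00}. Hjorth, Kechris, and Louveau already remarked on how little was known about potential complexity for general Polish groups \cite[p.~68]{HKL}. Since then, Scott analysis has been extended to all Polish group actions \cite{Hj00,Dru,Sol} and to metric structures \cite{BDNT}. Malicki \cite{Mal} extended the upper bound of \cite{HKL} to locally compact metric structures, and Allison \cite{All} found universal relations for non-Archimedean groups with a two-sided invariant metric. Both settings remain classifiable by countable structures. Lupini \cite{Lup} computed the potential classes of coset relations. Rosendal \cite{Ros} built a tower that is cofinal among all Borel equivalence relations, and which therefore leaves the realm of group actions. To our knowledge, no tower was known to do for all Polish groups what the Friedman-Stanley tower does for $S_\infty$.

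We show that one change in the definition of the jump produces such a tower. The \emph{metric jump} of a pseudometric space $Z$ is $Z^\nats$, where the distance between two sequences is the Hausdorff distance between their ranges. When all distances are $0$ or $\infty$, this is the Friedman-Stanley jump. Start from countably many copies of the real line, iterate the metric jump $\alpha$ times, and let $\M_\alpha$ be the relation of being at distance zero (Definition~\ref{def:tower}). Thus hereditarily countable sets are replaced by hereditarily separable closed sets. Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $1\le\alpha<\omega_1$ and let $E$ be an equivalence relation on a standard Borel space. Then $E$ is Borel reducible to $\M_\alpha$ if and only if
\begin{itemize}
\item $E$ is classifiable by a Polish group action, and
\item $E$ is potentially $\Pii{\alpha+1}$.
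\end{itemize}
Moreover, $\M_\alpha$ is Borel bireducible with the orbit equivalence relation of a free action of the isometry group of the Urysohn space.
\end{theorem}

So the metric tower is cofinal among the Borel equivalence relations classifiable by Polish group actions, and every multiplicative class has a universal orbit equivalence relation. For example, every potentially $\Pii{3}$ orbit equivalence relation, turbulent or not, admits separable closed subsets of $\ell_\infty$ as complete invariants (Example~\ref{ex:two}). The group action is essential here: Wang \cite{Wan} has shown that the $F_\sigma$ equivalence relations have no Borel upper bound at all.

The relation $E$ in Theorem~\ref{thm:main} need not be an orbit equivalence relation, and the action that classifies it may be arbitrarily complicated. Allison \cite[Section 2]{All} asked whether a potentially $\Gamma$ relation that reduces to a Borel idealistic relation must reduce to an idealistic relation of complexity $\Gamma$. We obtain a positive answer when $\Gamma$ is multiplicative and the target is an orbit equivalence relation.

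The reductions come from a continuous classification theorem. It is the analogue, for any Polish group and any number of orbits, of the passage from posets to continuous reductions in \cite{CMS}.

\begin{theorem}\label{thm:continuous}
Let $X$ be a Polish $G$-space and $1\le\alpha<\omega_1$. There is a continuous function on $X$ whose restriction to any $\Sig{\alpha}$-poset $Z\subseteq X$ reduces the orbit equivalence relation on $Z$ to $\M_\alpha$.
\end{theorem}

\noindent(An invariant set is a $\Sig{\alpha}$-poset if invariant $\Sig{\alpha}$ sets tell its orbits apart; see Definition~\ref{def:poset}.)

\smallskip

For $S_\infty$, every potential class that occurs has a universal orbit equivalence relation \cite{HKL}. This includes additive classes and difference classes $D(\Pii{\alpha})$. Our last theorem shows that this part of the theory does not extend, so the metric tower cannot be refined by universal relations for those classes.

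\begin{theorem}\label{thm:additive}
Let $2\le\alpha<\omega_1$ be a successor ordinal and let $F$ be classifiable by a Polish group action. If every potentially $\Sig{\alpha}$ orbit equivalence relation is Borel reducible to $F$, then $F$ is not potentially $\Del{\alpha+1}$. In particular, neither $\Sig{\alpha}$ nor $D(\Pii{\alpha})$ has a universal orbit equivalence relation.
\end{theorem}

\subsection*{Organization of the paper}
Sections~\ref{sec:prelim} and~\ref{sec:tools} collect the background and the tools. We prove Theorem~\ref{thm:continuous} in Section~\ref{sec:continuous}, Theorem~\ref{thm:main} in Section~\ref{sec:main}, and Theorem~\ref{thm:additive} in Section~\ref{sec:additive}. In Section~\ref{sec:conclusions} we compare the learning power of the two towers.

\section{Preliminaries}\label{sec:prelim}

Our references for descriptive set theory are \cite{Kec,Gao}. All ordinals are countable, and pseudometrics may take the value $\infty$.

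\subsection{Equivalence relations}
An \emph{orbit equivalence relation} is one induced by a Borel action of a Polish group on a standard Borel space. An equivalence relation is \emph{classifiable by a Polish group action} if it is Borel reducible to an orbit equivalence relation.

Let $\Gamma$ be a Borel class, or the class $D(\Pii{\xi})$ of differences of two $\Pii{\xi}$ sets. A relation on $X$ is \emph{potentially $\Gamma$} if it is $\Gamma$ in $(X,\sigma)^2$ for some Polish topology $\sigma$ generating the Borel sets of $X$. This property passes downwards under Borel reducibility. A potentially $\Gamma$ orbit equivalence relation is \emph{universal for $\Gamma$} if all the others are Borel reducible to it.

We use Louveau's separation theorem in its boldface form.

\begin{theorem}[\cite{Lou}]\label{thm:louveau}
Let $X,Y$ be Polish spaces, let $\xi\ge1$, and let $A,B\subseteq X\times Y$ be analytic. Suppose that for every $x$ some $\Pii{\xi}$ subset of $Y$ contains $A_x$ and is disjoint from $B_x$. Then, for some finer Polish topology $\sigma$ on $X$, some $\Pii{\xi}$ subset of $(X,\sigma)\times Y$ contains $A$ and is disjoint from $B$.
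\end{theorem}

\subsection{Polish group actions}
For a Polish group $G$ we fix a countable dense subgroup $G_0$ and a compatible right-invariant metric bounded by $1$. We write $\norm g$ for the distance from $g$ to the identity, so $\norm{gh}\le\norm g+\norm h$ and $\norm{g^{-1}}=\norm g$. Let $B_r=\{g:\norm g<r\}$.

A \emph{Polish $G$-space} is a Polish space with a continuous action of $G$. Every Borel action becomes continuous in a suitable Polish topology with the same Borel sets \cite[Theorem 5.2.1]{BK}.

For Borel $A\subseteq X$ and nonempty open $V\subseteq G$, the Vaught transform $A^{\triangle V}$ consists of the $x$ such that $\{g\in V:gx\in A\}$ is nonmeager. We put $A^\triangle=A^{\triangle G}$ and $A^*=X\setminus(X\setminus A)^\triangle$. With $W$ ranging over a countable basis of nonempty open sets of $G$, we have
\begin{equation}\label{eq:vaught}
\Big(\bigcup_nA_n\Big)^{\triangle V}=\bigcup_nA_n^{\triangle V},\qquad
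(X\setminus A)^{\triangle V}=\bigcup_{W\subseteq V}X\setminus A^{\triangle W},\qquad
A^*=\bigcap_WA^{\triangle W}.
\end{equation}
In a Polish $G$-space, $A^{\triangle V}$ is $\Sig{\alpha}$ whenever $A$ is.

\begin{theorem}[{\cite{Hj99}, \cite[Theorem 4.3.3]{Gao}}]\label{thm:hjorth}
Let $X$ be a Polish $G$-space and let $A_n\subseteq X$ be $\Sig{\alpha}$, for $n\in\nats$. There is a finer Polish topology on $X$ in which the action is continuous and every $A_n^{\triangle V}$ is open, and all of whose open sets are $\Sig{\alpha}$ in the original topology.
\end{theorem}

\begin{definition}\label{def:poset}
An invariant subset $Z$ of a Polish $G$-space $X$ is a \emph{$\Sig{\alpha}$-poset} if, for any two distinct orbits in $Z$, some invariant $\Sig{\alpha}$ subset of $X$ contains exactly one of them.
\end{definition}

For isomorphism of countable structures, the invariant $\Sig{\alpha}$ sets are those defined by $\Sigma^{\mathrm{inf}}_\alpha$-sentences, by Vaught's form of the L\'opez-Escobar theorem. So Definition~\ref{def:poset} extends the one in \cite{CMS}.

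\subsection{The metric tower}

\begin{definition}\label{def:tower}
We define spaces $H_\alpha$, each with a pseudometric $d$.
\begin{itemize}
\item $H_0=\nats\times\reals$, where $d((m,s),(n,t))$ is $|s-t|$ if $m=n$ and $\infty$ otherwise.
\item $H_{\alpha+1}=H_\alpha^\nats$, with
\[d(a,b)=\max\Big\{\sup_i\inf_jd(a_i,b_j),\ \sup_j\inf_id(a_i,b_j)\Big\}.\]
\item For limit $\lambda$, $H_\lambda=\prod_{\beta<\lambda}H_{\beta+1}$, with the supremum pseudometric.
\end{itemize}
For $a,b\in H_\alpha$, we let $a\mathrel{\M_\alpha}b$ if and only if $d(a,b)=0$.
\end{definition}

We regard $H_\alpha$ as a Polish space with the product topology. The function $d$ is then Borel, although it is not continuous for $\alpha\ge1$.

Points of $H_\alpha$ have \emph{level} $\alpha$, and points of different levels are at distance $\infty$. The \emph{members} of a point of successor level are its entries. The members of a point of limit level are the members of its coordinates. In both cases $d$ is the Hausdorff distance between the sets of members. We write
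\[\dist(z,u)=\inf\{d(z,w):w\text{ is a member of }u\},\]
which is $\infty$ if $u$ has level $0$.

The \emph{components} of $a\in H_\alpha$ are $a$, its members, their members, and so on. They are the values at $a$ of a fixed countable family of coordinate projections $p:H_\alpha\to H_\beta$, with $\beta\le\alpha$. If $d(u,v)<\varepsilon$, then each member of $u$ is at distance less than $\varepsilon$ from a member of $v$. Hence, if $a\mathrel{\M_\alpha}b$, every component of $a$ is a $d$-limit of components of $b$.

\begin{example}\label{ex:two}
The relation $\M_1$ is equality of nonempty closed subsets of $H_0$, so it is smooth. The relation $\M_2$ is Borel bireducible with equality of the norm closures of sequences in $[0,1]^\nats\subseteq\ell_\infty$. Indeed, $v\mapsto((n,v_n))_n$ embeds $[0,1]^\nats$ isometrically in $H_1$. Conversely, if $(z_j)$ is dense in $H_0$, then $u\mapsto(\min\{\dist(z_j,u),1\})_j$ turns $\min\{d,1\}$ into the supremum distance.
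\end{example}

\section{Some technical tools}\label{sec:tools}

\subsection{Scaling and tagging operators}
Let $u\in H_\alpha$. For $k\ge1$, we obtain $ku$ by replacing each component $(n,t)$ of level $0$ with $(n,kt)$. For $i\in\nats$, we obtain $u\otimes i$ by replacing it with $(\str{n,i},t)$, where $\str{\cdot,\cdot}$ is a pairing function on $\nats$. The second operator is taken from \cite{CMS}. For $t\in\reals$, let $\bar t\in H_\alpha$ be the point whose components of level $0$ all equal $(0,t)$. By induction on $\alpha$,
\[
d(ku,kv)=k\,d(u,v),\qquad d(\bar s,\bar t)=|s-t|,\qquad
d(u\otimes i,v\otimes j)=\begin{cases}d(u,v)&\text{if }i=j,\\ \infty&\text{otherwise.}\end{cases}
\]
For $\alpha\ge1$, let $[u,t]\in H_\alpha$ be obtained by interleaving the members of $u\otimes0$ with those of $\bar t\otimes1$, coordinatewise if $\alpha$ is a limit. Then
\[d([u,s],[v,t])=\max\{d(u,v),|s-t|\}.\]
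All these operators are continuous for the product topology.

\subsection{The functions $\rho_A$}
Let $X$ be a Polish $G$-space. We use a real-valued Vaught transform, in the spirit of \cite{BM}. For Borel $A\subseteq X$, put
\[\rho_A(x)=\inf\{r>0:x\in A^{\triangle B_r}\}.\]
Here and in the next lemma, the infimum of the empty set is $2$. So $\rho_A\le1$ on the invariant set $A^\triangle$, and $\rho_A=2$ elsewhere.

\begin{lemma}\label{lem:rho}
The following hold.
\begin{itemize}
\item[(a)] $|\rho_A(gx)-\rho_A(x)|\le\norm g$.
\item[(b)] If $A=\bigcup_nA_n$, then $\rho_A=\inf_n\rho_{A_n}$.
\item[(c)] If $U$ is open, then $\rho_U(x)=\inf\{\norm g:g\in G_0,\ gx\in U\}$.
\item[(d)] $\rho_{X\setminus A}(x)=\inf\{\norm g:g\in G_0,\ \rho_A(gx)>0\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Item (a) holds because $B_rg^{-1}\subseteq B_{r+\norm g}$, and (b) and (c) are immediate. For (d), note that $\rho_A(gx)>0$ if and only if $\{h:hx\in A\}$ is meager in some neighborhood $B_sg$ of $g$. The set $O$ of such $g$ is open. By the Baire property, $\{h\in B_r:hx\notin A\}$ is nonmeager exactly when $O$ meets $B_r$.
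\end{proof}

\subsection{Invariant $\Pii{\alpha+1}$ sets}
The next lemma is a Baire category argument of a familiar kind; compare \cite{Sol}.

\begin{lemma}\label{lem:gdelta}
Let $X$ be a Polish $G$-space, $\alpha\ge1$, and let $C_0,C_1$ be invariant $\Pii{\alpha+1}$ sets.
\begin{itemize}
\item[(a)] If $C_0\cap C_1=\emptyset$, $x_0\in C_0$, and $x_1\in C_1$, then some invariant $\Sig{\alpha}$ set contains exactly one of $x_0,x_1$.
\item[(b)] If $C_0$ is a single orbit $Gx$ and $V\subseteq G$ is open, then $Vx$ is relatively $\Sig{\alpha}$ in $Gx$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $C_i=\bigcap_nA_{i,n}$ with $A_{i,n}\in\Sig{\alpha}$. Let $\tau$ be the topology given by Theorem~\ref{thm:hjorth} for these sets. Since $C_i=C_i^*=\bigcap_{n,W}A_{i,n}^{\triangle W}$, both sets $C_i$ are $G_\delta$ in $\tau$.

Suppose that (a) fails. If $U$ is $\tau$-open, then $GU$ is invariant and $\tau$-open, hence $\Sig{\alpha}$. So $U$ meets $Gx_0$ if and only if it meets $Gx_1$, and the two orbits have the same $\tau$-closure. The traces of $C_0$ and $C_1$ on this closure are disjoint dense $G_\delta$ sets, which is impossible.

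For (b), Effros' theorem \cite[Theorem 3.2.4]{Gao} says that $g\mapsto gx$ is an open map onto any $G_\delta$ orbit. Hence $Vx$ is relatively $\tau$-open.
\end{proof}

\section{Proving Theorem~\ref{thm:continuous}}\label{sec:continuous}

Fix a Polish $G$-space $X$, a basis $(U_n)$ of $X$, and continuous functions $f_n:X\to[0,\infty)$ with $U_n=\{f_n>0\}$. We first define continuous maps $\varphi_\alpha:X\to H_\alpha$ which are not invariant, but are Lipschitz along orbits. All countable index sets are enumerated in a fixed way.

\begin{itemize}
\item The members of $\varphi_1(x)$ are the points
\begin{equation}\label{eq:phione}
\big(n,\ \norm g+\max\{0,2-kf_n(gx)\}+q\big),
\end{equation}
for $n,k\in\nats$, $g\in G_0$, and rational $q\ge0$.
\item For $\alpha\ge1$, the members of $\varphi_{\alpha+1}(x)$ are the points
\[[k\varphi_\alpha(gx),\norm g]\otimes k,\qquad\text{for }g\in G_0\text{ and }k\ge1.\]
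\item For limit $\lambda$, $\varphi_\lambda(x)=(\varphi_{\beta+1}(x))_{\beta<\lambda}$.
\end{itemize}

Write $d_\alpha(x,y)=d(\varphi_\alpha(x),\varphi_\alpha(y))$. By Lemma~\ref{lem:rho}(c), the members of $\varphi_1(x)$ form a dense subset of $\bigcup_n\{n\}\times[\rho_{U_n}(x),\infty)$. Therefore
\begin{equation}\label{eq:done}
d_1(x,y)=\sup_n|\rho_{U_n}(x)-\rho_{U_n}(y)|.
\end{equation}
At a successor step, the tags force members with the same $k$ to be compared. So, if $d_{\alpha+1}(x,y)<r$, then for all $g\in G_0$ and $k\ge1$ there is $h\in G_0$ with
\begin{equation}\label{eq:match}
d_\alpha(gx,hy)<r/k\qquad\text{and}\qquad\norm h<\norm g+r.
\end{equation}
The scaling thus gives arbitrarily good approximations at level $\alpha$ for a fixed cost in the group. This replaces the exact matching of types that is available for countable structures.

\begin{lemma}\label{lem:key}
For every $\alpha\ge1$ the following hold.
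\begin{itemize}
\item[(a)] $d_\alpha(x,tx)\le\norm t$ for all $t\in G$.
\item[(b)] $|\rho_A(x)-\rho_A(y)|\le d_\alpha(x,y)$ for every $\Sig{\alpha}$ set $A$.
\end{itemize}
\end{lemma}

\begin{proof}
We argue by induction. By Lemma~\ref{lem:rho}(b), the sets $A$ satisfying the inequality in (b) are closed under countable unions. This settles the limit case. The case $\alpha=1$ follows from \eqref{eq:done} and Lemma~\ref{lem:rho}(a). Assume now that both items hold for $\alpha$.

For (a), fix $g\in G_0$ and $k\ge1$, and let $h\in G_0$ tend to $gt^{-1}$. Then $k\,d_\alpha(gx,htx)\le k\norm{htg^{-1}}$ tends to $0$. Also $\norm h$ tends to $\norm{gt^{-1}}$, which is within $\norm t$ of $\norm g$. So $\dist(z,\varphi_{\alpha+1}(tx))\le\norm t$ for each member $z$ of $\varphi_{\alpha+1}(x)$. The other half of the Hausdorff distance is bounded in the same way, using $t^{-1}$.

For (b), it suffices to consider $A=X\setminus B$ with $B\in\Sig{\alpha}$. Suppose that $d_{\alpha+1}(x,y)<r$. Let $g\in G_0$ satisfy $\rho_B(gx)>0$. Choose $k$ with $r/k<\rho_B(gx)$, and then $h$ as in \eqref{eq:match}. By the induction hypothesis $\rho_B(hy)>0$, so $\rho_A(y)<\norm g+r$ by Lemma~\ref{lem:rho}(d). Taking the infimum over $g$ gives $\rho_A(y)\le\rho_A(x)+r$. If there is no such $g$, then $\rho_A(x)=2$ and this inequality is trivial. We conclude by symmetry.
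\end{proof}

We obtain invariants by forgetting $\norm g$ at the last step.

\begin{proof}[Proof of Theorem~\ref{thm:continuous}]
Define $\psi_1$ like $\varphi_1$, omitting the summand $\norm g$ from \eqref{eq:phione}. For $\alpha\ge1$ and limit $\lambda$, put
\[\psi_{\alpha+1}(x)=(\varphi_\alpha(gx))_{g\in G_0},\qquad\psi_\lambda(x)=(\psi_{\beta+1}(x))_{\beta<\lambda}.\]
Each $\psi_\alpha:X\to H_\alpha$ is continuous. It suffices to prove the following:
\begin{itemize}
\item[(i)] if $x$ and $y$ lie in the same orbit, then $\psi_\alpha(x)\mathrel{\M_\alpha}\psi_\alpha(y)$;
\item[(ii)] if $\psi_\alpha(x)\mathrel{\M_\alpha}\psi_\alpha(y)$, then $x$ and $y$ lie in the same invariant $\Sig{\alpha}$ sets.
\end{itemize}

The closure of the members of $\psi_1(x)$ meets the $n$-th line in $[0,\infty)$ if $Gx$ meets $U_n$, and in $[2,\infty)$ otherwise. This gives (i) and (ii) for $\alpha=1$.

Consider $\alpha+1$, with $\alpha\ge1$. By Lemma~\ref{lem:key}(a), the members of $\psi_{\alpha+1}(x)$ are $d$-dense in $\varphi_\alpha(Gx)$. This gives (i). For (ii), let $A=\bigcup_n(X\setminus B_n)$ be invariant, with $B_n\in\Sig{\alpha}$, and let $x\in A$. Since $\rho_A(x)=0$, Lemma~\ref{lem:rho} provides $n$ and $g\in G_0$ with $\rho_{B_n}(gx)>0$. By assumption there is $h\in G_0$ with $d_\alpha(gx,hy)<\rho_{B_n}(gx)$. Then $\rho_{B_n}(hy)>0$ by Lemma~\ref{lem:key}(b). Hence $\rho_A(y)\le1$, that is, $y\in A^\triangle=A$.

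At a limit $\lambda$, item (i) is immediate. For (ii), write an invariant $\Sig{\lambda}$ set as $A=\bigcup_nA_n$ with each $A_n$ of lower class. Then $A=\bigcup_nA_n^\triangle$ is a union of invariant sets of lower class, and the previous cases apply.
\end{proof}

\section{Proving Theorem~\ref{thm:main}}\label{sec:main}

\subsection{The right-to-left direction}
We have to transfer a bound on the complexity of $E$ to the space on which the group acts. The orbit equivalence relation there may be non-Borel, and $E$ carries no notion of genericity within its classes. Theorem~\ref{thm:louveau}, applied to the relation that links the two spaces, requires neither.

\begin{proposition}\label{prop:transfer}
Let $\alpha\ge1$ and let $E$ be a potentially $\Pii{\alpha+1}$ equivalence relation on $Y$. Let $f:Y\to X$ be a Borel reduction of $E$ to the orbit equivalence relation of a Polish $G$-space. Then there is a finer Polish topology on $X$ in which the action is continuous and $Z=G\cdot f(Y)$ is a $\Sig{\alpha}$-poset.
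\end{proposition}

\begin{proof}
Give $Y$ a Polish topology in which $E$ is $\Pii{\alpha+1}$. Consider the analytic subsets of $X\times Y$
\begin{align*}
A&=\{(x,y):x\in Gf(y)\},\\
B&=\{(x,y):(\exists y')\,(x\in Gf(y')\text{ and }(y,y')\notin E)\}.
\end{align*}
If $x\in Z$, then $A_x$ is an $E$-class and $B_x$ is its complement. Otherwise both sections are empty. By Theorem~\ref{thm:louveau}, there are a finer Polish topology $\sigma$ on $X$ and a $\Pii{\alpha+1}$ set $P\subseteq(X,\sigma)\times Y$ which contains $A$ and misses $B$.

The set of $x$ such that $P_x$ contains two $E$-inequivalent points is analytic, and it is disjoint from the analytic set $Z$. By Lusin's separation theorem it is disjoint from some Borel set $Z'\supseteq Z$. Refining $\sigma$, we may assume that $Z'$ is clopen. For $y\in Y$ let
\[C_y=\{x\in Z':(x,y)\in P\}.\]
This set is $\Pii{\alpha+1}$ in $\sigma$ and contains $Gf(y)$. If $(y,y')\notin E$, then $C_y\cap C_{y'}=\emptyset$ by the choice of $Z'$.

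Apply Theorem~\ref{thm:hjorth}, in the original topology of $X$, to a countable basis of $\sigma$. We obtain a Polish topology $\tau$ in which the action is continuous and $U^{\triangle V}$ is open for every $\sigma$-open $U$. By \eqref{eq:vaught} and induction on $\xi$, the set $S^{\triangle V}$ is $\Sig{\xi}$ in $\tau$ whenever $S$ is $\Sig{\xi}$ in $\sigma$.

Hence each $C_y^*$ is an invariant $\Pii{\alpha+1}$ set in $\tau$ containing $f(y)$. For $(y,y')\notin E$ we have $C_y^*\cap C_{y'}^*=(C_y\cap C_{y'})^*=\emptyset$. By Lemma~\ref{lem:gdelta}(a), $Z$ is a $\Sig{\alpha}$-poset in $(X,\tau)$.
\end{proof}

Let $\psi_\alpha$ be the function that Theorem~\ref{thm:continuous} gives for the new topology. Then $\psi_\alpha\circ f$ is a Borel reduction of $E$ to $\M_\alpha$. This proves the right-to-left direction.

\subsection{The left-to-right direction}
Both conditions in Theorem~\ref{thm:main} pass downwards under Borel reducibility, so we only have to verify them for $\M_\alpha$.

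A direct count of quantifiers costs two Borel classes for each jump. As in \cite{HKL}, we save one by first checking that the components of lower level agree. Here they agree only up to approximation, and the triangle inequality absorbs the error.

\begin{proposition}\label{prop:complexity}
For $\alpha\ge1$, the relation $\M_\alpha$ is potentially $\Pii{\alpha+1}$. If $\alpha$ is $1$ or a limit, it is potentially $\Pii{\alpha}$.
\end{proposition}

\begin{proof}
Refine the topology of $H_\alpha$ to a Polish topology in which the countably many Borel functions $a\mapsto\dist(p(a),q(a))\in[0,\infty]$, for projections $p,q$, are continuous. All Borel classes below refer to its square. For $\beta\le\alpha$, let $R_\beta$ be the set of pairs $(a,b)$ such that every component of level less than $\beta$ of either point is a $d$-limit of components of the other. These sets decrease with $\beta$ and contain $\M_\alpha$.

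\smallskip
\noindent\textit{Claim:} If $p,q$ are projections to a level $\beta\ge1$ and $0\le r<\infty$, then the condition $d(p(a),q(b))\le r$ agrees on $R_\beta$ with a $\Pii{\beta}$ condition.

\begin{proof}[Proof of claim]
We use induction on $\beta$. Let $(a,b)\in R_\beta$, $u=p(a)$, and $v=q(b)$. Then $d(u,v)\le r$ if and only if, for all components $z$ of $a$ and $w$ of $b$ of a common level $\gamma<\beta$,
\begin{equation}\label{eq:compress}
\begin{split}
\dist(z,u)&\le\dist(w,v)+d(z,w)+r,\\
\dist(w,v)&\le\dist(z,u)+d(z,w)+r.
\end{split}
\end{equation}
Necessity is the triangle inequality. For sufficiency, let $w$ be a member of $v$ and $\varepsilon>0$. Since $(a,b)\in R_\beta$, some component $z$ of $a$ satisfies $d(z,w)<\varepsilon$. The first inequality gives $\dist(z,u)\le r+\varepsilon$, so $\dist(w,u)\le r+2\varepsilon$. The members of $u$ are treated symmetrically.

For $\gamma=0$, condition \eqref{eq:compress} is closed, because $d$ is continuous on $H_0^2$. For $\gamma\ge1$, its first line says that for every rational $s>0$,
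\[d(z,w)\le s\ \Longrightarrow\ \dist(z,u)\le\dist(w,v)+s+r.\]
The conclusion is closed, and the hypothesis agrees on $R_\gamma$ with a $\Pii{\gamma}$ condition. The second line is symmetric. So \eqref{eq:compress} agrees on $R_\beta$ with a $\Pii{\gamma+1}$ condition, and $\gamma+1\le\beta$. We conclude by intersecting over the countably many pairs of projections.
\end{proof}

It follows that, for projections to any level $\gamma\ge0$, the condition $d(p(a),q(b))<\varepsilon$ agrees on $R_\gamma$ with a $\Sig{\gamma+1}$ condition. Hence $R_{\gamma+1}$ is the intersection of $R_\gamma$ with a $\Pii{\gamma+2}$ set. By induction $R_\beta$ is $\Pii{\beta+1}$, and $R_\lambda=\bigcap_{\beta<\lambda}R_\beta$ is $\Pii{\lambda}$ for limit $\lambda$. Since $\M_\alpha=\{(a,b)\in R_\alpha:d(a,b)\le0\}$, the claim gives the first assertion and the limit case. Finally, $\M_1$ is smooth, hence potentially closed.
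\end{proof}

For the group action we use the coding of metric structures in the Urysohn space $\Ury$ from \cite{GK,EFP}; see also \cite{Che}.

\begin{proposition}\label{prop:action}
For $\alpha\ge1$, the relation $\M_\alpha$ is Borel bireducible with the orbit equivalence relation of a free Borel action of $\Iso(\Ury)$.
\end{proposition}

\begin{proof}
\emph{Coding structures.} By a metric structure we mean a nonempty Polish metric space with countably many unary and binary predicates, which take values in $[0,1]$ and are $1$-Lipschitz in each variable. For a Polish metric space $\Omega$, let $\mathrm{Kat}(\Omega)$ be the closure, in the supremum metric, of the finitely supported Kat\v etov functions on $\Omega$. A \emph{chain} is an increasing sequence $(\Omega_n)$ of nonempty closed subsets of $\Ury$, with dense union, such that $z\mapsto d_\Ury(z,\cdot)\restriction\Omega_n$ is an isometry of $\Omega_{n+1}$ onto $\mathrm{Kat}(\Omega_n)$ for each $n$.

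Kat\v etov's construction realizes every nonempty Polish metric space as the first term of a chain, in a way that is Borel in the distances between the points of a dense sequence \cite{GK,EFP}. An isometry between the first terms of two chains extends, term by term, to exactly one element of $\Iso(\Ury)$ carrying one chain to the other.

For a fixed signature, let $X$ consist of the chains together with the graphs of predicates on $\Omega_0$. All the requirements can be tested on dense sequences, so $X$ is a Borel subset of a product of Effros Borel spaces. The orbits of $\Iso(\Ury)$ on $X$ are the isomorphism classes of structures. The stabilizer of a point is isomorphic to the automorphism group of the structure it codes.

\smallskip
\emph{The structures $\Omega(a)$.} Let $\widehat H$ be the metric completion of $\bigsqcup_{\beta\le\alpha}H_\beta$ under $\min\{d,1\}$, with points at distance zero identified. For $a\in H_\alpha$, let $\Omega(a)\subseteq\widehat H$ be the closure of the set of components of $a$. Equip it with the continuous extensions of the following predicates:
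\begin{itemize}
\item the characteristic function of each level;
\item the functions $z\mapsto\min\{d(z,z_j),1\}$, where $(z_j)$ is a fixed dense sequence in $H_0$;
\item the function $m(z,u)=\min\{\dist(z,u),1\}$.
\end{itemize}
Let $\theta:H_\alpha\to X$ be a Borel map such that $\theta(a)$ codes $\Omega(a)$. If $a\mathrel{\M_\alpha}b$, then $\Omega(a)=\Omega(b)$.

Conversely, any isomorphism $\pi:\Omega(a)\to\Omega(b)$ is the identity, by induction on levels. On level $0$ this is forced by the unary predicates. If $u\in\Omega(a)$ and $v\in\Omega(b)$ have level $\beta\ge1$, their distance is
\[\sup_z|m(z,u)-m(z,v)|,\]
where $z$ ranges over the points of $\Omega(a)\cup\Omega(b)$ of lower level. This is clear for components and extends by continuity. If $\pi$ is the identity below level $\beta$, the supremum vanishes for $v=\pi(u)$.

In particular, an isomorphism identifies the unique points of level $\alpha$, so $a\mathrel{\M_\alpha}b$. Thus $\theta$ is a reduction, and the action is free on the analytic set $Z=\Iso(\Ury)\cdot\theta(H_\alpha)$.

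\smallskip
\emph{Decoding.} Let $u\in\Omega(a)$ have level $\beta\ge1$. Then $m(\cdot,u)$ is the distance to a closed set $S(u)\subseteq\Omega(a)$, which meets exactly the levels at which points of $H_\beta$ have members. If $u$ is a component, $S(u)$ is the closure of its members. In general it is a Hausdorff limit of such sets, which exists by completeness.

For the structure coded by $x\in Z$, the part of $S(u)$ in a given level is a Borel function of $(x,u)$, because its distance function is. Starting from the point of level $\alpha$, use Borel selectors to choose a dense sequence in each level of $S(u)$, and repeat this at each chosen point. At level $0$, read off a point of $H_0$ from the unary predicates. This assigns to each chosen point of level $\beta$ an element of $H_\beta$. By induction on $\beta$, that element represents the same point of $\widehat H$.

We obtain a Borel measurable map $e:Z\to H_\alpha$ such that $e(x)\mathrel{\M_\alpha}a$ whenever $x$ codes $\Omega(a)$. So $e$ is a reduction. Extend it to a Borel map on $X$. Then $Z$ is the projection of the Borel set $\{(x,g):g\cdot\theta(e(x))=x\}$, and this projection is injective by freeness. Hence $Z$ is Borel, and the action on $Z$ is as required.
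\end{proof}

Propositions~\ref{prop:complexity} and~\ref{prop:action} complete the proof of Theorem~\ref{thm:main}. Together with the theorem, they give the following.

\begin{corollary}\label{cor:universal}
For every $\xi\ge1$ there is a universal orbit equivalence relation for $\Pii{\xi}$. It is Borel bireducible with $\M_\xi$ if $\xi$ is $1$ or a limit, and with $\M_{\xi-1}$ otherwise. A Borel equivalence relation is classifiable by a Polish group action if and only if it is Borel reducible to some $\M_\alpha$.
\end{corollary}

\section{Additive and difference classes}\label{sec:additive}

We now prove Theorem~\ref{thm:additive}. A subgroup of a Polish group is \emph{Polishable} if it carries a finer Polish group topology; such a topology is unique. We attach to each tree $T$ a Polishable subgroup of a compact group, which is $\Sig{\alpha}$ when $T$ is well-founded and $\Pii{\alpha+1}$-hard otherwise. We then extract from a reduction an analytic condition on $T$ that rules out the second case. The use of trees follows a familiar pattern from Banach space theory \cite{Bos}.

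\subsection{A family of subgroups}
The first construction is an iterated sum, similar to those used in \cite{SR,Lup} to obtain subgroups of high complexity. For each ordinal $\eta$ we define a compact abelian group $K_\eta$, a subgroup $L_\eta$ with a group norm $\nu$, and a homomorphism $\ell:L_\eta\to\torus=\reals/\mathbb Z$ with $|\ell(y)|\le\nu(y)$. Here $|t|$ is the distance from $t$ to $0$ in $\torus$.

Let $K_0=L_0=\torus$, $\nu(t)=|t|$, and $\ell(t)=t$. For $\eta\ge1$, let $(\eta_n)$ list every ordinal below $\eta$ infinitely often, and let $K_\eta=\prod_nK_{\eta_n}$. For $y\in\prod_nL_{\eta_n}$, put
\[\nu(y)=\sum_n\big(2^{-n}\nu(y_n)+|\ell(y_n)|\big),\]
and put $\nu(y)=\infty$ for all other $y\in K_\eta$. Let $L_\eta=\{y:\nu(y)<\infty\}$ and $\ell(y)=\sum_n\ell(y_n)$.

The group $(L_\eta,\nu)$ is isometric to a closed subgroup of a weighted $\ell_1$-sum of the groups $L_{\eta_n}$ and copies of $\torus$. So, by induction, it is complete and separable, and its inclusion in $K_\eta$ is continuous with dense range.

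\begin{lemma}\label{lem:groups}
Let $\eta\ge1$. In the topology of $K_\eta$, the following hold.
\begin{itemize}
\item[(a)] Each ball $\{\nu\le r\}$ is $\Pii{\eta}$, and $\ell$ is $\Sig{\eta+1}$-measurable on $L_\eta$.
\item[(b)] Let $A\subseteq2^\nats$ be $\Sig{\eta}$, $c\in[0,1/2]$, and $\varepsilon>0$. There is a continuous $u:2^\nats\to K_\eta$ such that, for all $t$,
\[c\,1_A(t)\le\nu(u(t))\le c\,1_A(t)+\varepsilon\qquad\text{and}\qquad\ell(u(t))=c\,1_A(t).\]
\end{itemize}
\end{lemma}

\begin{proof}
Both items are proved by induction, using that $\nu$ and $\ell$ are continuous on $K_0$.

(a) By the induction hypothesis, the sets $\{y:\nu(y_n)>q\}$ are $\Sig{\eta}$, and $y\mapsto\ell(y_n)$ is $\Sig{\eta}$-measurable on its domain. The ball $\{\nu\le r\}$ is contained in the $\Pii{\eta}$ set $\{y:(\forall n)\,\nu(y_n)\le2^nr\}$. Within this set, the condition that some partial sum of the series defining $\nu(y)$ exceeds $r$ is relatively $\Sig{\eta}$. So the ball is $\Pii{\eta}$. The function $\ell$ is a pointwise limit of $\Sig{\eta}$-measurable functions, so it is $\Sig{\eta+1}$-measurable.

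(b) Write $A$ as a disjoint union of sets $Q_k$ as follows. If $\eta=1$, each $Q_k$ is clopen, and we put $\xi_k=0$. Otherwise each $Q_k$ is the difference of two nested $\Sig{\xi_k}$ sets, with $1\le\xi_k<\eta$.

There is a continuous $v_k:2^\nats\to K_{\xi_k}$ such that $\nu\circ v_k$ is bounded and $\ell\circ v_k=c\,1_{Q_k}$. This is trivial if $\xi_k=0$. Otherwise we subtract two functions given by the induction hypothesis. Choose distinct indices $n_k$ with $\eta_{n_k}=\xi_k$, so large that $\sum_k2^{-n_k}\sup(\nu\circ v_k)\le\varepsilon$. Let $u(t)$ be $v_k(t)$ in coordinate $n_k$, and $0$ in all other coordinates. Since the sets $Q_k$ are disjoint, $u$ is as required.
\end{proof}

Fix $\eta\ge1$ and let $\alpha=\eta+1$. Let $K$ be the compact group of all families $y=(y_s)$ in $K_\eta$ indexed by $s\in\nats^{<\nats}$. Let $D\subseteq K$ consist of the finitely supported families with values in a fixed countable $\nu$-dense subgroup of $L_\eta$. It is dense in $K$. For a tree $T\subseteq\nats^{<\nats}$, put
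\[\nu_T(y)=\sup\Big\{\sum_{s\in I}\nu(y_s):I\subseteq\nats^{<\nats}\text{ is finite and }I\cap T\text{ is an antichain}\Big\}.\]
The group $\{\nu_T<\infty\}$ is complete under $\nu_T$. Let $L^T$ be the closure of $D$ in it. This is a Polishable subgroup of $K$.

\begin{lemma}\label{lem:trees}
If $T$ is well-founded, then $L^T$ is $\Sig{\alpha}$ in $K$. If $T$ is ill-founded, then $L^T$ is $\Pii{\alpha+1}$-hard.
\end{lemma}

\begin{proof}
Let $T$ be well-founded. The sets $\{\nu_T\le r\}$ are $\Pii{\eta}$ by Lemma~\ref{lem:groups}(a), so it suffices to show that every $y$ with $\nu_T(y)<\infty$ lies in $L^T$. Outside $T$ the norm is an $\ell_1$-sum, so the restriction of $y$ to the complement of $T$ lies in $L^T$. Let $y^s$ be the restriction of $y$ to the nodes of $T$ extending $s$. Antichains above different immediate successors of $s$ combine into an antichain, so $\sum_n\nu_T(y^{sn})\le\nu_T(y)$. Thus $y^s$ is the sum of its $s$-th coordinate and of the norm-convergent series $\sum_ny^{sn}$. By induction on the rank of $s$, every $y^s$ lies in $L^T$. Hence so does $y$.

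Now let $T$ have an infinite branch. A family in $L_\eta$ supported on this branch lies in $L^T$ if and only if $\nu(y_s)\to0$ along the branch. Let $B\subseteq2^\nats$ be $\Pii{\eta+2}$, and write $B=\bigcap_m\bigcup_kP_{m,k}$ with $P_{m,k}\in\Pii{\eta}$ increasing in $k$. Let $u_{m,k}$ be given by Lemma~\ref{lem:groups}(b) for the complement of $P_{m,k}$, with $c=2^{-m-1}$ and $\varepsilon=2^{-m-k}$. The doubly indexed family $\nu(u_{m,k}(t))$ tends to $0$ exactly when, for each $m$, we have $t\in P_{m,k}$ for almost all $k$. This means that $t\in B$. Placing the functions $u_{m,k}$ on the nodes of the branch, we obtain a continuous reduction of $B$ to $L^T$.
\end{proof}

\subsection{The subgroup attached to a measurable map}
Let $F$ be an equivalence relation on a Polish space $Y$ which is $\Del{\alpha+1}$ and classifiable by a Polish group action. By Theorem~\ref{thm:main}, there is a Borel reduction $h$ of $F$ to the orbit equivalence relation of a free Polish $G$-space $X$. For $y\mathrel Fy'$, let $\delta(y,y')=\norm g$, where $g$ is the unique element with $g\cdot h(y')=h(y)$. This is a Borel function on $F$.

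Let $\mu$ be the Haar probability measure of $K$, and let $|\cdot|$ be a compatible group norm on $K$. We write $L^0(K,Y)$ for the Polish space of measurable maps from $K$ to $Y$, modulo null sets, with convergence in measure. For $f\in L^0(K,Y)$, define
\begin{gather*}
N_f=\{z\in K:f(x)\mathrel Ff(x+z)\text{ for almost every }x\},\\
\nu_f(z)=|z|+\int\delta(f(x),f(x+z))\,d\mu(x)\qquad(z\in N_f).
\end{gather*}

\begin{lemma}\label{lem:stabilizer}
The set $N_f$ is a Polishable subgroup of $K$, and the sets $\{\nu_f<\varepsilon\}$ form a neighborhood basis of $0$ in its Polish topology. If $N_f$ is dense in $K$, then every subgroup of $N_f$ that is closed in this topology is $\Del{\alpha+1}$ in $K$.
\end{lemma}

\begin{proof}
The Polish group $L^0(K,G)\rtimes K$ acts continuously on $L^0(K,X)$ by
\[((c,z)\cdot u)(x)=c(x)\cdot u(x+z).\]
The stabilizer of $h\circ f$ is closed. Since $G$ acts freely, the projection $(c,z)\mapsto z$ maps this stabilizer bijectively onto $N_f$, and $\nu_f(z)=|z|+\int\norm{c(x)}\,d\mu(x)$. This proves the first assertion.

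Suppose that $N_f$ is dense, so that it acts ergodically on $K$ by translation. For any $z\in K$, the set $\{x:f(x)\mathrel Ff(x+z)\}$ is $N_f$-invariant modulo null sets, because $K$ is abelian. So it is conull if $z\in N_f$, and null otherwise.

By Lusin's theorem, $f$ is continuous on a compact set $C$ with $\mu(C)>1/2$. The set $R=\{(z,x):x\in C,\ x+z\in C\}$ is closed, and all its sections $R_z$ have positive measure. Split $R$ into two $\Sig{\alpha+1}$ sets $R^+$ and $R^-$, according to whether $f(x)\mathrel Ff(x+z)$ holds or fails. Then
\[N_f=\{z:\mu(R^+_z)>0\},\qquad K\setminus N_f=\{z:\mu(R^-_z)>0\}.\]
The quantifier ``for a set of positive measure'' preserves additive Borel classes \cite[22.25]{Kec}. Hence $N_f$ is $\Del{\alpha+1}$.

Finally, $N_f$ is the orbit of $0$ under its own translation action on $K$. By Lemma~\ref{lem:gdelta}(b), every set that is closed in its Polish topology is relatively $\Pii{\alpha}$ in $N_f$. Such a set is therefore $\Del{\alpha+1}$ in $K$.
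\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:additive}]
Write $\alpha=\eta+1$. Towards a contradiction, suppose that $F$ is as above and that every potentially $\Sig{\alpha}$ orbit equivalence relation is Borel reducible to $F$. Let $\mathcal A$ be the set of trees $T$ for which there is $f\in L^0(K,Y)$ such that
\begin{itemize}
\item[(i)] $D\subseteq N_f$;
\item[(ii)] $\nu_T$ and $\nu_f$ induce the same group topology on $D$.
\end{itemize}
Fix $z\in D$. Then $\nu_T(z)$ is a Borel function of $T$. Moreover, for every bounded Borel function $b$ on $Y^2$, the integral $\int b(f(x),f(x+z))\,d\mu(x)$ is a Borel function of $f$. Indeed, it is continuous when $b$ is continuous, and Borelness is preserved under bounded pointwise limits. Since $D$ is countable, (i) and (ii) define a Borel set of pairs $(T,f)$. So $\mathcal A$ is analytic.

Let $T$ be well-founded. By Lemma~\ref{lem:trees}, the coset relation of $L^T$ on $K$ is a $\Sig{\alpha}$ orbit equivalence relation, so it has a Borel reduction $f$ to $F$. Then $N_f=L^T$, and the two Polish topologies on this group coincide. Hence $T\in\mathcal A$.

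The set of well-founded trees is not analytic, so $\mathcal A$ contains an ill-founded tree $T$. Let $f$ witness this. By (ii), the identity of $D$ extends to an isomorphism between its completions, that is, from $L^T$ onto the closure of $D$ in $N_f$. Both groups are continuously included in $K$, so this isomorphism is the identity. Thus $L^T$ is a closed subgroup of $N_f$, and $N_f$ is dense in $K$ by (i). By Lemma~\ref{lem:stabilizer}, $L^T$ is $\Del{\alpha+1}$. This contradicts Lemma~\ref{lem:trees}.

The last assertion of the theorem follows from $\Sig{\alpha}\subseteq D(\Pii{\alpha})\subseteq\Del{\alpha+1}$.
\end{proof}

\begin{corollary}\label{cor:strict}
If $1\le\beta<\alpha$, then $\M_\beta$ is strictly below $\M_\alpha$ under Borel reducibility. Moreover, the level $\alpha$ in Theorem~\ref{thm:continuous} cannot be lowered to $\beta$, even if Borel reductions are allowed.
\end{corollary}

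\begin{proof}
By Theorem~\ref{thm:main} the tower is increasing, and $\M_{\beta+1}$ lies above every potentially $\Sig{\beta+1}$ orbit equivalence relation. By Theorem~\ref{thm:additive}, $\M_{\beta+1}$ is not potentially $\Pii{\beta+1}$, so it does not reduce to $\M_\beta$. For the second assertion, take the action of Proposition~\ref{prop:action}. Proposition~\ref{prop:transfer}, applied to the identity map, makes it a $\Sig{\alpha}$-poset.
\end{proof}

\section{Conclusions}\label{sec:conclusions}

The metric jumps play for all Polish groups the role that the Friedman-Stanley jumps play for $S_\infty$. By Theorem~\ref{thm:main} and \cite{HKL}, the same isomorphism relations are Borel reducible to $\M_\alpha$ and to $=_\nats^{\alpha+}$. On the other hand, $\M_2$ already lies above turbulent actions, so it is not classifiable by countable structures.

Countable families of structures cannot detect this difference. Recall from \cite{CMS} that such a family is \emph{$E$-learnable} if isomorphism on the copies of its members is continuously reducible to $E$.

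\begin{proposition}
For finite $n\ge1$, a countable family of structures is $\M_n$-learnable if and only if it is $=_\nats^{n+}$-learnable.
\end{proposition}

\begin{proof}
The map $i\mapsto(i,0)$ induces a continuous reduction of $=_\nats^{n+}$ to $\M_n$, which gives one direction.

For the other, an induction shows that $\{d<r\}$ is $\Sig{2k+1}$ in the product topology of $H_k^2$. Suppose that $a,b\in H_n$ are $\M_n$-inequivalent. Up to exchanging them, some member $z$ of $a$ satisfies $\dist(z,b)>\varepsilon$ for some $\varepsilon>0$. Then $\{c:\dist(z,c)<\varepsilon\}$ is an $\M_n$-invariant $\Sig{2n-1}$ set containing $a$ but not $b$. Pull such sets back along a continuous reduction, extend them to $\Sig{2n-1}$ sets of structures, and take Vaught transforms. This shows that an $\M_n$-learnable family is a $\Sigma^{\mathrm{inf}}_{2n-1}$-poset. By \cite[Theorem 1.1]{CMS}, it is $=_\nats^{n+}$-learnable.
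\end{proof}

Thus $n$ jumps suffice for a countable $\Sigma^{\mathrm{inf}}_{2n-1}$-poset, while by Corollary~\ref{cor:strict} an arbitrary $\Sig{2n-1}$-poset may need $2n-1$.

We leave two questions open. Can $\Del{\alpha+1}$ be replaced by $\Sig{\alpha+1}$ in Theorem~\ref{thm:additive}? More strongly, under the hypotheses of that theorem, must $\M_\alpha$ be Borel reducible to $F$?

\end{document}
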